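\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}

\begin{document}

\title[Incompressible Sobolev models]{Incompressible Sobolev flows on $\TT^{2}$ realize every ergodic transformation of finite entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an ergodic transformation of a nonatomic probability space has finite entropy if and only if it is isomorphic to the time one map, with Lebesgue measure, of a time periodic divergence free vector field on $\TT^{2}$ which lies in $W^{1,p}$ for every $p<\infty$. Thus von Neumann's realization problem, which has a negative answer for $C^{\infty}$ maps, has a positive answer for flows with one weak derivative.
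\end{abstract}

\maketitle

\section{Introduction}

We show that finite entropy is the only restriction on an ergodic transformation generated by an incompressible velocity field with one derivative in $L^{p}$.

The realization problem, which goes back to von Neumann \cite{vN}, asks which measure preserving transformations are isomorphic to a volume preserving diffeomorphism of a compact manifold, see \cite[Problem 7.7]{FK}. Kushnirenko \cite{Ku} proved that the entropy has to be finite, and his argument uses only one derivative. No other restriction valid in all dimensions was known until the recent construction \cite{OAI} of a zero entropy transformation with no $C^{\infty}$ volume preserving model. That proof relies on distortion estimates, which need more than one derivative.

Restrictions coming from distortion can disappear when there is exactly one derivative. By a theorem of Gurevic and Oseledec a conservative $C^{2}$ Anosov diffeomorphism preserves a smooth measure, whereas Kosloff \cite{Kos} constructed conservative $C^{1}$ Anosov diffeomorphisms with no absolutely continuous invariant measure at all. He did so by fitting a differentiable structure, one scale at a time, to a specially designed symbolic measure. This suggests asking whether \emph{every} symbolic measure can be fitted in this way, or whether some invariant other than entropy survives at one derivative.

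Easier versions of the question are understood. Every ergodic transformation of finite entropy is realized by a toral automorphism with a possibly singular measure, and by an area preserving homeomorphism \cite{LT,QS}. For homeomorphisms even the entropy restriction disappears \cite{CM}. We work with the flows of DiPerna and Lions \cite{DL}, generated by divergence free fields in $W^{1,p}$. For $p>1$ Kushnirenko's restriction is still present: Bru\`e, Colombo and Johansson \cite[Theorem 1.2]{BCJ} proved that the time one map has integrable Lyapunov exponents and satisfies Ruelle's inequality, so its entropy is finite. There are two difficulties in proving a converse.
\begin{itemize}
\item Under Lebesgue measure the binary digits of a point are independent, so the correlations of the given process have to be produced by the field at all scales. Treating each dyadic time scale by an arbitrary permutation of cubes has a cost of order one per scale, which is not summable.
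\item The entropy of blocks converges at no particular rate, and different orbits may have their correlations at different scales.
\end{itemize}
Our result is the following.

\begin{thm}\label{thm:main}
Let $d\geq2$ and let $T$ be an ergodic automorphism of a standard nonatomic probability space. The following are equivalent.

(i) $T$ has finite entropy.

(ii) For some $p>1$, $T$ is isomorphic to the time one map, with Lebesgue measure, of a divergence free field $v\in L^{1}([0,1];W^{1,p}(\TT^{d}))$.

(iii) The same holds with one field $v$ which belongs to $L^{\infty}([0,1];W^{1,p}(\TT^{d}))$ for every $p<\infty$.
\end{thm}

The implication (ii)$\Rightarrow$(i) is the result of \cite{BCJ} just quoted, and we prove (i)$\Rightarrow$(iii). It applies for instance to all $K$-automorphisms of finite entropy and to the example of \cite{OAI}. The fields are H\"older continuous in space with every exponent below one. Their flows are defined almost everywhere and are not continuous, and we do not settle the corresponding question for Lipschitz or $C^{1}$ maps.

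The main point of the proof is that the cost of a scale can be reduced to the \emph{mutual information} between neighbouring blocks at that scale, and these quantities telescope. Several ideas are borrowed. Matching towers with cubes is in the spirit of Anosov and Katok \cite{AK}, and the exchange of expanding and contracting directions is that of Ma\~n\'e and Bochi \cite{Bo}. The hierarchy of buffers resembles the simulation of Hennie and Stearns \cite{HS}. We use Bene\v{s} networks \cite{Be} and the leftover hash lemma \cite{ILL}. Rotations of squares as building blocks of rough flows appear in \cite{De,EZ}, the baker's map is obtained from rotations in \cite{EZ}, and self similar Sobolev flows which pinch sets appear in \cite{ACM}.

Section \ref{sec:prelim} collects the basic moves and ends with an outline of the construction. Section \ref{sec:partitions} contains the inductive construction of a sequence of partitions for $T$, together with the information estimates. In Section \ref{sec:coupling} we realize the coupling of two neighbouring blocks by few operations on digits. In Section \ref{sec:flow} these operations are assembled into a vector field. The appendix proves that the rotation of a cube inside itself is generated by a Sobolev field.

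\section{Preliminaries and an outline of the construction}\label{sec:prelim}

\subsection{Sobolev flows}

Sets and maps are considered modulo null sets, logarithms are to base $2$, $\Omega=[0,1]^{d}$, and $|\cdot|$ is volume. A field $v:[0,1]\times\RR^{d}\to\RR^{d}$ is \emph{admissible} if it is divergence free, vanishes outside a bounded set, and has finite \emph{cost} $\int_{0}^{1}\|\nabla v_{t}\|_{p}\,dt$ for every $p<\infty$. By \cite{DL} it has a unique measure preserving flow along its integral curves, this flow is invertible, and convergence of fields in $L^{1}_{t}W^{1,p}_{x}$ implies convergence of the flows in measure.

The time one maps of admissible fields form a group $\cG$, which is normalized by affine maps. Those coming from fields which vanish outside $\Omega$ form a subgroup $\cG(\Omega)$. Such fields are also fields on $\TT^{d}$. A change of time whose derivative is proportional to $1+\sum_{p\in\mathbb N}c_{p}\|\nabla v_{t}\|_{p}$, with small $c_{p}>0$, puts an admissible field in $L^{\infty}_{t}W^{1,p}_{x}$ for all $p$. It is therefore enough to find an element of $\cG(\Omega)$ which is isomorphic to $T$.

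A countable linearly ordered family of fields in $\Omega$ with summable costs can be \emph{concatenated}, by running them in disjoint time intervals arranged in the given order. The time one map of the result is the limit in measure of the maps given by any increasing exhaustive sequence of subfamilies.

\subsection{Turns and binary digits}

A box has sides parallel to the axes. A \emph{turn} of $\Omega$ is the quarter rotation $(x_{i},x_{i'})\mapsto(x_{i'},1-x_{i})$ in a coordinate plane, extended by the identity outside $\Omega$. Turns of other boxes are defined by translating and rescaling the axes.

\begin{thm}\label{thm:turn}
The turns of $\Omega$ belong to $\cG(\Omega)$.
\end{thm}

This is proved in the appendix. A \emph{layer} is a simultaneous turn of countably many disjoint boxes whose ratios of sides are bounded by a fixed constant. Its \emph{size} is the total volume of the boxes. By scaling, a layer of size $\sigma$ has cost at most $C_{p}\sigma^{1/p}$.

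A dyadic cube has \emph{depth} $m$ if its side is $2^{-m}$, and the $m$-th binary digit of a coordinate is said to have depth $m$. A bar denotes complementation of digits.

\begin{lem}\label{lem:moves}
Each of the following maps of a cube is a product of a bounded number of layers inside it.

(a) A cyclic translation of one coordinate in each subcube of depth $m$, by an amount depending on the subcube.

(b) The baker's map, which moves the first digit of one coordinate to the front of another.

(c) The \emph{swap} $(y,z)\mapsto(z,\bar{y})$ of the strings of digits of two coordinates at the depths in $(m,m']$.

(d) The \emph{ring step}, which shifts one such string up and the other down by one place, each passing its end digit to the other. The ends of the two strings may be offset by a bounded amount.

(e) The \emph{flip} of one digit of depth $m$, conditioned in any way on the other digits of depth at most $m$.
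\end{lem}

\begin{proof}
Half turns of a box and of two complementary slabs in it produce a cyclic translation. Every translation is a sum of two whose slabs have relative width between $1/4$ and $3/4$. This gives (a) and (e). Turning the two halves of a box and then turning the whole box backwards acts on digits by $(by,z)\mapsto(bz,\bar{y})\mapsto(y,bz)$, which is (b). For (c), turn the cubes of depth $m$ and turn back those of depth $m'$. For (d), apply baker's maps at the top of the two strings and inverse baker's maps at their bottom.
\end{proof}

We will use the following fact \cite{Be}.
\begin{equation}\label{eq:benes}
\parbox{0.85\textwidth}{Every permutation of a finite set $S_{1}\times\dots\times S_{n}$ is a product of $2n-1$ permutations which change only one coordinate each, in the order $1,\dots,n,\dots,1$.}
\end{equation}
Indeed, the permutation defines a regular bipartite multigraph on two copies of $S_{2}\times\dots\times S_{n}$. Colour its edges by $S_{1}$ using K\"onig's theorem, and apply induction to each colour. By (d) and (e) it follows that any permutation of the subcubes of depth $n$ by translations is a product of $Cn^{2}$ layers.

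We also use the following \emph{packing principle}, proved by placing cubes in decreasing order of size. A countable family of dyadic cubes can be translated so as to tile any finite disjoint union of dyadic cubes with the same total volume, provided none of the latter is smaller than a member of the family.

A \emph{piecewise translation} is a bijection which translates each member of a countable partition into dyadic cubes, called its pieces, onto a dyadic cube.

\begin{lem}\label{lem:repair}
Let $\Phi$ be a piecewise translation supported in disjoint dyadic cubes of total volume $\epsilon$, each of them invariant and a union of pieces. Let $\tau(n)$ be the volume of the pieces of depth greater than $n$ in these cubes, and suppose that $\tau$ decays exponentially. Then for every $n$, $\Phi$ is generated by a field in these cubes of cost at most
\[
C_{p}n^{2}\epsilon^{1/p}+C_{p}\sum_{j\geq0}(2^{j}n)^{2}\tau(2^{j}n)^{1/p}.
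\]
\end{lem}

\begin{proof}
In each of the cubes of depth at most $n$, choose a permutation of the cubes of depth $n$ which agrees with $\Phi$ on the pieces of depth at most $n$. The rest of $\Phi$ is supported on the deeper pieces, whose union is a union of cubes of depth $n$. Conjugating by another such permutation puts this support in one dyadic cube with at most $2^{d}$ times its volume. Repeat with $2n,4n,\dots$ and concatenate.
\end{proof}

\subsection{Outline of the construction}

At level $k$ we divide each orbit of $T$ into \emph{epochs} of length about $n_{k}$, separated by \emph{breaks}. The name of an epoch will be represented by a cube whose volume is the probability of the name. During a break the flow has to pass from the cube of one name to the cube of the next, with the correct joint law.

After hashing, this transition needs arbitrary permutations only on a number of digits comparable to the mutual information of the two names. The remaining work is to move long strings of digits from one depth to another. This requires stretching, but the same stretching serves all levels. Each cube is stretched and restored periodically by the lower levels, and a few turns at the right moments convert this motion into the required transport.

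\section{The partitions}\label{sec:partitions}

Let $(X,\mu,T)$ be ergodic with finite entropy, and let $\cP$ be a finite generator, which exists by Krieger's theorem. Write $\iota(A)=-\log\mu(A)$. The construction depends on a large integer $L$, which is fixed in Section \ref{sec:flow}. For $k\geq0$ let
\[
n_{k}=1000L\cdot100^{k},\qquad\lambda_{k}=\lceil100^{k}/(k+1)^{2}\rceil,\qquad\epsilon_{k}=2^{-\sqrt{n_{k}}}.
\]
Put $\lambda_{-2}=\lambda_{-1}=1$, $h_{k}=L\lambda_{k}$ and $a_{k}=2h_{k-1}$. Then
\begin{equation}\label{eq:slack}
a_{k}\leq n_{k}/(k+1)^{2}\qquad(k\geq0).
\end{equation}
Constants $C,c>0$ depend only on $d$ and $\#\cP$, and in particular not on $L$. Constants $C_{p}$ may also depend on $p$ and $L$. A sequence of sets indexed by $k$ is \emph{negligible} if their measures are $O(2^{-c'a_{k}})$ for some $c'>0$.

\subsection{Epochs and breaks}

All intervals are intervals of integer times along an orbit, chosen measurably and equivariantly. By Alpern's lemma \cite{Al} there is for each $k$ a set of \emph{$k$-markers} whose return times are $n_{k}$ or $n_{k}+1$.

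A \emph{$0$-break} is an interval of $n_{0}/4$ steps starting at a $0$-marker, and the \emph{$0$-epochs} are the closed intervals between the $0$-breaks. The $0$-breaks are also called $(-1)$-epochs. The first step of a $0$-epoch of odd length is called \emph{idle}.

Each $k$-epoch carries a \emph{profile} $e_{k}$. It starts from $0$, is constant on idle steps, and changes by $\pm L$ on all other steps. It repeatedly climbs to $h_{k}$ and descends to $0$, and the last excursion is lowered so that the profile ends at $0$. A full excursion is called a \emph{loop}. It has at most $3\lambda_{k}$ steps.

For each $(k+1)$-marker take the first $k$-epoch which starts after it. The interval between the zeros of $e_{k}$ nearest to one third and to two thirds of this epoch is a \emph{$(k+1)$-break}. The \emph{$(k+1)$-epochs} are the closed intervals between these breaks. Each is a concatenation of intervals joining zeros of $e_{k}$ or of $e_{k-1}$. It therefore has an even number of non-idle steps, and $e_{k+1}$ is well defined.

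For $k\geq0$ a $k$-epoch has length between $n_{k}/2$ and $2n_{k}$. A $k$-break has length at least $n_{k}/800$ and lies in a $(k-1)$-epoch. Given a $(k+1)$-epoch, we always denote the $k$-epochs which meet it, and the $k$-breaks between them, by
\[
E_{0},J_{1},E_{1},\dots,J_{l},E_{l},\qquad1\leq l\leq401.
\]

\subsection{Splitting sets into pieces of dyadic measure}

\begin{lem}\label{lem:padding}
Let $\xi$ be a countable partition of $X$, $Y$ a union of its atoms, $M\geq1$ and $0<\delta<1$. There is a function $U:X\to[0,1)$ with the following properties.

(a) $U$ is uniformly distributed and independent of $\xi$.

(b) The joint law of $\xi$ and $(U\circ T^{t})_{|t|\leq M}$ is within $(2M+2)\delta$, in total variation, of the law which makes all of them independent.

(c) For $j\geq0$, among any $n$ consecutive visits to $Y$ at most $2^{-j}n+1$ have $U<4^{-j}\delta$.
\end{lem}

\begin{proof}
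Partition $X$ into two towers of heights greater than $2M/\delta$, and divide them into columns according to $\xi$-names. Identify the base of a column of height $H$ with $[0,1)^{H}$, and let $U'$ be the $t$-th coordinate on the $t$-th floor. Then $U'$ satisfies (a), and it satisfies (b) with error $\delta$.

Let $\xi'$ be $\xi$ refined by $\{U'<\delta\}$. We choose $Y=Y_{0}\supset Y_{1}\supset\cdots$ so that $Y_{j+1}$ contains a quarter of each atom of $\xi'|Y_{j}$, and contains no two consecutive points of an orbit of the map induced on $Y_{j}$. To do so, colour $Y_{j}$ with three colours so that consecutive points differ, using towers of heights $2$ and $3$. Let $\zeta_{n}$ record the colours and the $\xi'$-atoms at the induced times $|t|\leq n$. Select a quarter of each atom of $\zeta_{2}$ of the first colour, then of each atom of $\zeta_{1}$ of the second, then of each atom of $\zeta_{0}$ of the third, always avoiding neighbours of selected points. This excludes at most half of each atom.

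Let $V$ be uniform and independent of $\xi'$, with $Y\cap\{V<4^{-j}\}=Y_{j}$. Put $U=\delta V$ on $\{U'<\delta\}$ and $U=U'$ elsewhere.
\end{proof}

A \emph{splitting of level $k$} is the following operation. We are given a countable partition of a set $Y$, and for each of its atoms $A$ an integer $m(A)$ which is at least the \emph{standard depth}
\[
\lceil\iota(A)/d\rceil+30a_{k}.
\]
Write $\mu(A)=\sum_{j\geq0}b_{j}2^{-d(m(A)+j)}$ with integers $b_{j}\geq0$, where $b_{j}<2^{d}$ for $j\geq1$. We cut $A$ into \emph{pieces}, of which $b_{j}$ have measure $2^{-d(m(A)+j)}$ and are said to have \emph{rank} $j$.

The cutting is done by the function $U$ of Lemma \ref{lem:padding}, with $M=10n_{k+2}$ and $\delta=2^{-30da_{k}}$. Here $\xi$ records, at all times $|t|\leq M$, the partitions defined so far and the epochs of levels up to $k+2$. The pieces correspond to intervals of values of $U$, with higher ranks closer to $0$. Hence
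\begin{equation}\label{eq:rank}
\text{rank}>j\quad\Longrightarrow\quad U<4^{-j}\delta .
\end{equation}

\subsection{The inductive construction}

We attach to every $k$-epoch, $k\geq-1$, three successively finer countably valued names: its \emph{raw cell}, its \emph{coarse cell} and its \emph{cell}. A name is identified with the set of starting points of the epochs which have this name, or with the image of this set at another time of the epoch. The \emph{kept cell} of a $k$-break is the cell of the $(k-1)$-epoch which contains it.

\textbf{The base of the induction.} The raw cell of a $(-1)$-epoch is its $\cP$-name. The raw cell of a $0$-epoch is its $\cP$-name together with the cells of the two adjacent $(-1)$-epochs.

\textbf{From raw cells to cells.} Refine the raw $k$-cells by a \emph{label}. The label records the positions of the epochs of levels $k$, $k+1$, $k+2$ within distance $3n_{k+2}$. If $k\geq1$ and the epoch contains a $(k+1)$-break, it also records the three integers \eqref{eq:label} of that break. It takes at most $n_{k+2}^{C}$ values.

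Apply a splitting of level $k$ with standard depths. Its pieces are the coarse $k$-cells. The $k$-cells are obtained by dividing the $U$-interval of each coarse cell into $2^{d(h_{k-1}+h_{k})}$ equal parts. The \emph{padding} of this operation is the number $30da_{k}+d(h_{k-1}+h_{k})$.

\textbf{From $k$-cells to raw $(k+1)$-cells.} Let $w_{1}$ be the cell of $E_{0}$. For $i=1,2,\dots$ in turn, consider the set of starting points of all the breaks $J_{i}$. Let $s$ be the kept cell of $J_{i}$, let $w=w_{i}$, and let $u$ be the cell of $E_{i}$. We view these as sets of starting points of $J_{i}$, so that $w,u\subset s$. Apply a splitting of level $k$ to the atoms $A=w\cap u$, with the depths \eqref{eq:depth} below, and call its pieces $w_{i+1}$. The padding of this operation is $30da_{k}$. The raw cell of the $(k+1)$-epoch is $w_{l+1}$.

\textbf{Choice of the labels.} Let $k\geq2$ and $a=a_{k}$, and let $x$ be the starting point of $J_{i}$. Let $I_{w}$ be the interval spanned by $E_{0},\dots,E_{i-1}$, let $I_{u}=E_{i}$, and let $I_{A}$ be the interval spanned by both. For $*\in\{w,u,A\}$ let $\eta_{*}$ be the partition of the starting points of $k$-breaks according to $i$ and to the positions and raw cells of the $(k-1)$-epochs which meet $I_{*}$. Put
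\begin{equation}\label{eq:label}
\ell_{*}=\min\{n_{k},\lfloor\iota(\eta_{*}(x))/a\rfloor\}.
\end{equation}
These numbers are available as soon as the raw $(k-1)$-cells are defined, so the definition of the labels is not circular.

The set $*$ is obtained from $\eta_{*}(x)$ by at most $C$ of the operations above. They are those performed on the $(k-1)$-epochs meeting $I_{*}$, on the $(k-1)$-breaks and $k$-epochs in $I_{*}$, and on those of $J_{1},\dots,J_{i-1}$ which lie in $I_{*}$. Let $\pi_{*}\leq Ca$ be the sum of their paddings. The kept cell $s$ determines $i$, $\ell_{*}$ and $\pi_{*}$.

\textbf{Choice of the depths.} Let $\alpha,\beta,\gamma$ be the values of
\[
\left\lceil\frac{a\ell_{*}+\pi_{*}+2a-\iota(s)}{da}\right\rceil
\]
for $*=w,u,A$ respectively. They depend only on $s$. With $q=2^{da}$, we call $A=w\cap u$ \emph{typical} if
\begin{equation}\label{eq:typical}
q^{\alpha}\mu(w|s),\quad q^{\beta}\mu(u|s),\quad q^{\gamma}\mu(A|s)\quad\text{all lie in }[1,q^{3}].
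\end{equation}
We call $s$ \emph{regular} if $k\geq k_{0}$, $\gamma\leq(K+2)n_{k+1}/a$, and the typical atoms have conditional measure at least $1-\epsilon_{k}$ in $s$. Here $K$ is the constant of Lemma \ref{lem:depth}, and $k_{0}\geq2$ is sufficiently large in terms of $L$. If $s$ is not regular we use the standard depths. If it is regular we use
\begin{equation}\label{eq:depth}
m(A)=\max\{\lceil\iota(A)/d\rceil+30a,\ \iota(s)/d+(\gamma+24)a\},
\end{equation}
and we put
\[
r=r(s)=\alpha+\beta-\gamma+4 .
\]
Up to a bounded error, $r$ is the mutual information of $w$ and $u$ given $s$, in units of $da$ bits. Since $A\subset w$ and $A\subset u$, \eqref{eq:typical} gives $\gamma\geq\max(\alpha,\beta)-3$. Summing $\mu(A|s)\leq q^{r-1}\mu(w|s)\mu(u|s)$ over the typical atoms gives $r\geq1$. Thus
\begin{equation}\label{eq:r}
1\leq r\leq\min(\alpha,\beta)+7\leq\gamma+10 .
\end{equation}

\subsection{Information estimates}

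\begin{lem}\label{lem:depth}
There is $K$, depending only on $d$ and $\#\cP$, such that for $k\geq0$ and $t\geq0$ the $k$-cells with $\iota>Kn_{k}+t$ have total measure at most $Cn_{k}^{2}2^{-ct/(k+1)}$.
\end{lem}

\begin{proof}
In \eqref{eq:depth} we always have $\iota(A)\geq a\ell_{A}$, and so $dm(A)\leq\iota(A)+Ca$. This does not use the bound on $\gamma$. Hence every operation of level $j$ cuts an atom into at most $2^{Ca_{j}}$ parts of each rank.

A $k$-cell is determined by the following data on an interval of length at most $3n_{k}$: the $\cP$-name, the positions of the epochs of levels up to $k$, the labels, and the part chosen at each operation. For $j\geq0$ there are at most $Cn_{k}/n_{j}$ epochs and operations of level $j$, and level $-1$ is counted with level $0$. In a prefix code each takes $C(a_{j}+\log n_{j})$ bits, plus the rank of the part chosen.

Let $R$ be the largest rank which occurs. By \eqref{eq:rank} and Lemma \ref{lem:padding}(c), the ranks at $n$ consecutive uses of one splitting add up to at most $2n+R$. There are at most $C(k+1)$ different splittings. By \eqref{eq:slack} the code therefore has length at most $Kn_{k}+C(k+1)R$.

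By Kraft's inequality, $\iota$ exceeds the code length by $t/2$ only on a set of measure at most $2^{-t/2}$. By \eqref{eq:rank}, $\mu(R>j)\leq Cn_{k}^{2}4^{-j}$.
\end{proof}

\begin{lem}\label{lem:typical}
For the $k$-breaks, the union of the atoms which are not typical and of the kept cells which are not regular is negligible.
\end{lem}

\begin{proof}
We follow $\iota$ along the refinements which lead from $\eta_{*}(x)$ to $*$. Refining by a label with $n$ values does not decrease $\iota$, and increases it by more than $\log n+t$ only on a set of measure at most $2^{-t}$. So outside a negligible set all the labels together add at most $a/2$.

Consider next one splitting. The current partition is measurable with respect to the partition $\xi$ used in it, and determines the boundedly many times at which it is applied and the atoms at these times. If the variables in Lemma \ref{lem:padding}(b) were independent, the measure of the current set would be multiplied by the product of the relative measures of the chosen parts in their atoms. Two measures on a countable set at distance $\delta'$ in $\ell^{1}$ have ratio in $[1/2,2]$ outside a set of measure $2\delta'$. Hence this product formula holds up to a factor $2$ outside a negligible set.

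Each factor contributes to $\iota$ at least the padding of its operation. It contributes at most the padding plus $d$ if the rank is $0$ and the depth is standard. The first statement shows that
\begin{equation}\label{eq:lower}
\iota(*)\geq\iota(\eta_{*}(x))+\pi_{*}-a
\end{equation}
outside a negligible set, whatever depths were used.

For $*=A$, \eqref{eq:lower} implies $\mu(A|s)\leq q^{3-\gamma}$, and then the depth \eqref{eq:depth} is standard. Thus nonstandard depths are negligible at all levels, and so are positive ranks by \eqref{eq:rank}. It follows that also $\iota(*)\leq\iota(\eta_{*}(x))+\pi_{*}+a$ outside a negligible set.

By Lemma \ref{lem:depth}, $\iota(A)\leq(K+1)n_{k+1}$ outside a negligible set, and for large $k$ the truncation in \eqref{eq:label} then has no effect. The two inequalities now give \eqref{eq:typical} and the required bound on $\gamma$. Finally apply Markov's inequality, noting that $\sqrt{n_{k}}=o(a_{k})$.
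\end{proof}

Let $\varrho_{k}(x)=a_{k}r(s)/n_{k}$ if $x$ lies in a $k$-break with a regular kept cell $s$, and $\varrho_{k}(x)=0$ otherwise. The next estimate is the reason that the field has finite cost.

\begin{prop}\label{prop:sum}
The function $\sum_{k}\varrho_{k}$ belongs to $L^{p}(\mu)$ for every $p<\infty$.
\end{prop}

\begin{proof}
The \emph{column} of a $0$-epoch is the half open interval made of this epoch and the preceding break. The column of a $(k+1)$-epoch is the union of the columns of $E_{1},\dots,E_{l}$. The $k$-columns partition the orbit, and their ends are within $n_{k}/10$ of the ends of their epochs. Averaging over $k$-columns is the conditional expectation on a $\sigma$-algebra $\cF_{k}$, and $\cF_{k+1}\subset\cF_{k}$.

For a $k$-epoch $E$ let $\Delta(E)\geq0$ be $\iota$ of its cell minus $\iota$ of the kept cell of the preceding break. Let $g_{k}$ be equal, on the column of $E$, to $\Delta(E)$ divided by the length of the column. On the column of a $(k+1)$-epoch $\hat{E}$, let $\theta_{k+1}$ be $\sum_{i}a_{k}r(s_{i})$ divided by the length of the column. The sum is over those $J_{i}$ whose kept cell $s_{i}$ is regular. By Lemma \ref{lem:depth} and \eqref{eq:r}, both sequences are bounded in every $L^{p}$.

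If $s_{i}$ is regular, its atom is typical and the piece has rank $0$, then \eqref{eq:typical} gives
\[
\iota(w_{i+1})\leq\iota(w_{i})+\Delta(E_{i})-a_{k}r(s_{i})+Ca_{k}.
\]
The kept cell preceding $\hat{E}$ is $w_{1}$. Outside a negligible set, passing from the raw cell to the cell adds at most $Ca_{k}$ to $\iota$. Summing over $i$, we get outside a negligible union of columns
\[
\sum_{i}a_{k}r(s_{i})+\Delta(\hat{E})\leq\sum_{i=1}^{l}\Delta(E_{i})+Ca_{k}.
\]
Consequently $\theta_{k+1}+g_{k+1}\leq\mathbb{E}(g_{k}|\cF_{k+1})+z_{k+1}$ with $z_{k}\geq0$, where $\sum\|z_{k}\|_{p}<\infty$ by \eqref{eq:slack} and H\"older's inequality. Put $Z=g_{0}+\sum z_{k}$. Telescoping gives
\[
\mathbb{E}(\theta_{1}+\dots+\theta_{k}|\cF_{k})\leq\mathbb{E}(Z|\cF_{k}).
\]
We now use Garsia's argument \cite{Ga}. Let $p>1$, fix $n$, and let $S_{k}=\theta_{k}+\dots+\theta_{n}$, which is $\cF_{k}$-measurable. Then
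\[
\int S_{1}^{p}\leq p\sum_{k}\int\theta_{k}S_{k}^{p-1}
=p\sum_{k}\int(S_{k}^{p-1}-S_{k+1}^{p-1})(\theta_{1}+\dots+\theta_{k})
\leq p\int ZS_{1}^{p-1}.
\]
Hence $\|\sum\theta_{k}\|_{p}\leq p\|Z\|_{p}$.

Each $J_{i}$ lies within distance $n_{k+1}$ of the column of $\hat{E}$. So for $f\geq0$ we have $\int\varrho_{k}f\leq C\int\theta_{k+1}f^{*}$, where $f^{*}$ is the two sided ergodic maximal function. The maximal inequality and duality finish the proof.
\end{proof}

\section{Realization of the coupling of two names}\label{sec:coupling}

Fix a regular kept cell $s$ of a $k$-break. Write $a=a_{k}$, $\epsilon=\epsilon_{k}$ and $N=\gamma+21$. Group the binary digits of each coordinate of a unit cube into \emph{letters} of $a$ digits. The $j$-th letters of the $d$ coordinates form the $j$-th \emph{row}, an element of the group $\BB=(\ZZ/2^{a})^{d}$ of order $q$. We allow three \emph{instructions} on the first $N$ rows.
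\begin{itemize}
\item A \emph{move of range $n$} permutes the positions of the letters, displacing each by at most $n$ rows, where $n\geq1$.
\item A \emph{shear} adds to the rows below the $j$-th a function of the first $j$ rows.
\item A \emph{rewrite} applies to the last letter of row $N$ a permutation which depends on all the other letters of the first $N$ rows.
\end{itemize}
Rows $N+1$, $N+2$, $N+3$ are \emph{spare}. An instruction may have the side effect of permuting the possible contents of the spare rows. It leaves all deeper digits unchanged.

\begin{prop}\label{prop:coupling}
Suppose that the sets $w\subset s$ are represented by dyadic cubes of volumes $\mu(w|s)$ which tile the unit cube, and likewise the sets $u\subset s$. There is a piecewise translation $\Phi$ with the following properties.

(i) Its pieces correspond to the pieces of the splitting of $s$, and have their conditional measures as volumes. A piece of the atom $w\cap u$ lies in the cube of $w$ and is mapped into the cube of $u$.

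(ii) $\Phi$ is a composition of moves of total range at most $CN$, at most $C$ shears, at most $Cr$ rewrites, and one piecewise translation, the \emph{repair}, supported in a dyadic cube of volume at most $C\epsilon$. Each factor acts by a translation on the current image of each piece.

The repair is chosen last, so the side effects of the instructions may be arbitrary.
\end{prop}

\begin{proof}
\textbf{Step 1: hashing.} Put $\alpha'=\alpha+7$ and $\beta'=\beta+7$, so that
\[
r\leq\alpha',\beta'\qquad\text{and}\qquad N=\alpha'+\beta'-r+11 .
\]
Regard words $W\in\BB^{\alpha'}$ and $V\in\BB^{\beta'}$ as cubes. Spread the conditional measure of each typical atom $w\cap u$ evenly over the pairs $(W,V)$ with $W$ in the cube of $w$ and $V$ in the cube of $u$. This gives a measure $\kappa$ of mass at least $1-\epsilon$ whose marginals are at most uniform. By \eqref{eq:typical}, on its support
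\begin{equation}\label{eq:density}
q^{r-10}\leq q^{\alpha'+\beta'}\kappa(W,V)\leq q^{r-1}.
\end{equation}

Write $W=(\bc,\by_{1}')$ and $V=(\bc',\by_{2}')$, where $\bc$ and $\bc'$ are the first $r$ rows. For functions $H_{1},H_{2}$ put
\[
\by_{1}=\by_{1}'+H_{1}(\bc),\qquad\by_{2}=\by_{2}'+H_{2}(\bc').
\]
Choose $H_{2}$ uniformly at random and let $n=q^{\beta'-r}$. Two different words $V$ have the same $\by_{2}$ with probability at most $1/n$. For fixed $W$, the measure $q^{\alpha'}\kappa(W,\cdot)$ has mass at most one and, by \eqref{eq:density}, atoms at most $1/(qn)$. So the expected squared $\ell^{2}$ distance between its image under $V\mapsto\by_{2}$ and the constant measure of the same mass is at most $1/(qn)$. The expected $\ell^{1}$ distance is then at most $q^{-1/2}$.

We can therefore fix $H_{2}$ so that the $\kappa$-law of $(\bc,\by_{1},\by_{2})$ is within $\epsilon+q^{-1/2}$ of uniform in $\ell^{1}$. In the same way we fix $H_{1}$ so that this holds for $(\bc',\by_{1},\by_{2})$.

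\textbf{Step 2: an approximate solution.} For each $(\by_{1},\by_{2})$ consider the matrix
\[
M(\bc,\bc')=\lfloor q^{N}\kappa(W,V)\rfloor .
\]
By \eqref{eq:density} the rounding loses at most a proportion $1/q$. Decrease the entries until all row and column sums are at most $q^{11}$. By Step 1 this loses at most $2(\epsilon+q^{-1/2})q^{N}$ over all the matrices together. There is then a permutation $(\bc,\bz)\mapsto(\bc',\bz')$ of $\BB^{r}\times\BB^{11}$ which takes $M(\bc,\bc')$ designated elements from $\bc$ to $\bc'$.

Let $\Phi_{0}$ be the following permutation of $\BB^{N}$:
\[
(\bc,\by_{1}',\by_{2},\bz)\mapsto(\bc,\by_{1},\by_{2},\bz)\mapsto(\bc',\by_{2},\by_{1},\bz')\mapsto(\bc',\by_{2}',\by_{1},\bz').
\]
Call a word \emph{good} if it passes through a designated element. As $k\geq k_{0}$, good words have density at least $1-4\epsilon$. Those which go from the cube of $w$ to the cube of $u$ have volume at most $\mu(w\cap u|s)$.

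The outer arrows are shears. For the middle one, move $(\bc,\bz)$ to the last $r+11$ rows and apply \eqref{eq:benes} to its $d(r+11)$ letters. Their positions admit a cyclic permutation of bounded range, which runs up through the even positions and down through the odd ones. So one move of bounded range suffices between consecutive rewrites. A last move puts the rows in the required order.

\textbf{Step 3: gathering the errors.} Let $B\subset\BB^{N}$ be the $\Phi_{0}$-image of the words which are not good. Add to rows $2,\dots,N$ a uniformly random function of row $1$. For given values of these rows, the number of first rows which complete them to a word in the image of $B$ is a sum of independent indicators with mean at most $4\epsilon q$. It exceeds $8\epsilon q$ with probability at most $e^{-\epsilon q}$, and $e^{-\epsilon q}<q^{-N}$ for $k\geq k_{0}$. So for some shear it never does.

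A permutation of row $1$ depending on the other rows now takes the image of $B$ into a fixed dyadic cube of volume at most $C\epsilon$. Let $\Gamma$ be the composition of these two maps. It needs one shear, at most $C$ rewrites, and moves of total range $CN$. Let $\Gamma'$ be a similar sequence of instructions which inverts $\Gamma$ on the first $N$ rows.

\textbf{Step 4: the exact solution.} With the side effects included, $\Phi_{1}=\Gamma'\Gamma\Phi_{0}$ permutes the cubes of depth $(N+3)a$ and acts on the first $N$ rows as $\Phi_{0}$. By \eqref{eq:depth} no piece of the splitting is larger than these cubes.

For each atom $w\cap u$, tile the good cubes which go from $w$ to $u$ by some of its pieces of rank $0$, and put $\Phi=\Phi_{1}$ there. By the packing principle, the remaining pieces belonging to $w$ tile the rest of the cube of $w$. Indeed this rest is either a finite union of cubes of depth $(N+3)a$ or the whole cube of $w$. The same holds for $u$. Let $\Phi$ translate each remaining piece from its place in the first tiling to its place in the second. The repair $\Gamma'^{-1}\Phi\Phi_{0}^{-1}\Gamma^{-1}$ is the identity outside the small cube of Step 3.
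\end{proof}

If $s$ is not regular, the packing principle alone gives a map $\Phi$ satisfying (i). In this case we regard all of $\Phi$ as a repair.

\section{The Sobolev models}\label{sec:flow}

\subsection{Executing instructions in a moving cube}

We say that a map $F$ \emph{carries} a dyadic cube $Q$ along $[t_{0},t_{1}]$ with profile $e$ if each $F^{t-t_{0}}$ maps $Q$ affinely onto a dyadic box, with linear part
\[
\operatorname{diag}(2^{\pm e(t)},2^{\mp e(t)},1,\dots,1)
\]
followed by a power of the quarter rotation of the $(x_{1},x_{2})$-plane.

In our applications these boxes are disjoint, so we can alter the motion by applying a map of the box at time $t$ just after arriving there. We describe such maps in the coordinates of $Q$. At time $t$, the $j$-th digit of a coordinate of $Q$ has \emph{actual depth} $j-e(t)$, $j+e(t)$ or $j$, according as this coordinate is stretched, contracted or neither. Lemma \ref{lem:moves} applies with actual depths in place of depths, as long as the digits which are changed have actual depth greater than $e(t)$.

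\begin{lem}\label{lem:execute}
Let a cube be carried along a $k$-break with profile $e=e_{k-1}$. A move of range $n$ can be executed in $Cn$ loops, and a shear in one loop. These use at most $CN$ layers at the times when $e=0$ or $e=a/2$, and none at other times. A rewrite needs two moves of bounded range and one further loop, which we call \emph{heavy}, with at most $CL$ layers at each of its times. At each time the map applied permutes the cubes of depth $(N+3)a$ by translations.
\end{lem}

\begin{proof}
A shear is executed at a zero of $e$, one letter at a time, by Lemma \ref{lem:moves}(a).

At a zero of $e$ we can swap two letters of the same row. At the top of a loop, where $e=h_{k-1}=a/2$, we can swap letter $j+1$ of the stretched coordinate with letter $j$ of the contracted one. List the positions of the first $N+3$ rows as a path, row by row. Then any set of disjoint transpositions of neighbours on this path takes $C$ loops, up to complementations.

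A permutation of a path with displacements at most $n'$ is a product of $Cn'$ such sets. Indeed, cut the path into blocks of length $2n'$. Equally many elements must cross each cut in the two directions, and they lie within $n'$ of it. Exchange them first, and then permute within the blocks, in both cases by odd--even transposition sorting.

A swap performed twice complements both its letters. Doing this along a suitable set of edges of the path, we cancel in $C$ more loops all complementations, except possibly one in the last spare row. This executes the move.

For a rewrite, move the letter to the $x_{1}$-position of row $N+2$. During the next loop we hold the $x_{1}$- and $x_{2}$-digits of this row at their initial actual depths. A unit change of $e$ shifts these two strings in opposite directions, and one ring step brings them back while disturbing only spare rows. So holding takes $L$ ring steps at each time.

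Throughout the loop, the digits of the first $N$ rows have actual depth at most $(N+\frac{1}{2})a$, so they can serve as conditions for flips of the held digits. By \eqref{eq:benes} the rewrite is a product of $2a-1$ flips at the bottom of the held strings, separated by single ring steps of these strings. As $a=2L\lambda_{k-1}$, we can distribute them over the loop with at most $CL$ at each time. Finally move the letter back.
\end{proof}

All boxes used here have ratios of sides bounded in terms of $L$.

\textbf{Choice of $L$.} For a regular kept cell, the instructions of Proposition \ref{prop:coupling} need at most $C(N+r)\leq C(K+2)n_{k}/a_{k}$ loops, including one for the repair. The break contains at least $cn_{k}/\lambda_{k-1}=2cLn_{k}/a_{k}$ loops. Since $C$, $c$ and $K$ do not depend on $L$, we can fix $L$ so that at most half of the loops are needed.

\textbf{Choice of the heavy loops.} Use the other half of the loops to give each rewrite its own run of consecutive loops, all runs being of the same length and as long as possible. One loop of each run will be the heavy one. Let $\nu(x)$ be the number of levels $k$ for which the step arriving at $x$ lies in a heavy loop of a $k$-break.

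\begin{cor}\label{cor:heavy}
The heavy loops can be chosen so that $\sum_{j}\mu(\nu>j)^{1/p}<\infty$ for every $p<\infty$.
\end{cor}

\begin{proof}
Choose them uniformly in their runs, independently for all kept cells. This does not affect the partitions of Section \ref{sec:partitions}. For fixed $x$, $\nu(x)$ is a sum of independent indicators with means at most $C\varrho_{k}(x)$. Its $p$-th moment is therefore at most $C_{p}(1+\sum\varrho_{k}(x))^{p}$. By Proposition \ref{prop:sum}, for almost every choice $\nu$ lies in all the spaces $L^{p}(\mu)$.
\end{proof}

\subsection{Definition of the maps $F_{k}$}

We construct maps $F_{k}\in\cG(\Omega)$ and dyadic boxes $Q_{k}(x)$, $x\in X$, with the following properties for $k\geq0$. The boxes $Q_{-1}$ are defined on the $0$-breaks only.
\begin{enumerate}
\item For $x$ in a $k$-epoch, the box $Q_{k}(x)$ carries the same information as the cell of this epoch together with the position of $x$ in it. Also $Q_{k}(x)\subset Q_{k-1}(x)$, with equality in the interior of a $k$-break.
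\item The distinct boxes $Q_{k}(x)$ tile $\Omega$, and $\mu\{x:Q_{k}(x)=Q\}=|Q|$ for each of them.
\item Along a $k$-epoch, $F_{k}$ carries the initial cube through the boxes $Q_{k}$ with profile $e_{k}$. Along a $k$-break, it carries the initial cube $Q_{k-1}$ through the boxes $Q_{k-1}$ with profile $e_{k-1}$.
\end{enumerate}

\textbf{The base of the induction.} Take one cube for each coarse $(-1)$-cell and each time of its closed interval, and one for each coarse $0$-cell and each interior time of its epoch. The volume of each cube is the measure of its coarse cell. These volumes add up to one, so we can tile $\Omega$ by the cubes.

Represent the cells by the subcubes of relative depth $2L$, to which at time $t$ we apply the $e(t)$-th power of the baker's map of the coarse cube. Here $e$ is $e_{-1}$ or $e_{0}$. At the two ends of a $0$-epoch, pack the cubes of the coarse $0$-cells into those of the adjacent $(-1)$-cells.

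Let $F_{0}$ translate each coarse cube to the next one in time, and then apply in it the power $e(t+1)-e(t)$ of the baker's map. By Lemmas \ref{lem:repair} and \ref{lem:depth}, $F_{0}\in\cG(\Omega)$.

\textbf{Joining the epochs.} Assume that $F_{k}$ and $Q_{k}$ are given. We treat the breaks $J_{1},J_{2},\dots$ in turn. Suppose that the names $w_{i}$ are represented by cubes of the correct volumes at the start of $J_{i}$. For $i=1$ this is given by $Q_{k}$. These cubes tile the cubes of the kept cells, and so do the cubes of the cells $u$ at the end of $J_{i}$. By (3) we may identify the cube of a kept cell at these two times.

Insert along $J_{i}$ the map $\Phi$ of Section \ref{sec:coupling}. The instructions are executed as in Lemma \ref{lem:execute}, and the repair is applied all at once at a zero of $e_{k-1}$ after the start of $J_{i}$. The pieces of $\Phi$ represent the names $w_{i+1}$. They lie in the cubes of $w_{i}$ before the break and in those of $u$ after it, and every inserted map translates them. So they are carried affinely from the start of the $(k+1)$-epoch to the start of $J_{i+1}$, or to the end of this epoch if $i=l$.

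In the end each raw $(k+1)$-cell has a cube which is carried along its epoch. Its profile $\tilde{e}\leq h_{k}$ is $e_{k}$ on the $k$-epochs and $e_{k-1}$ on the $k$-breaks. Pack the coarse cells into these cubes.

\textbf{Changing the profile.} Every non-idle step expands one of the first two axes by $2^{L}$ and contracts the other. A quarter rotation just before the step exchanges their roles. So by inserting such rotations we can replace the profile $\tilde{e}$ by $e_{k+1}$. They are needed only at times when one of these two profiles vanishes or changes direction, and such times have measure at most $C/\lambda_{k-1}$.

To insert a rotation, turn all the cubes of depth $m+h_{k}$ in the current box of the coarse cell, where $m$ is the depth of its initial cube. Represent the $(k+1)$-cells by the subcubes of depth $m+h_{k}+h_{k+1}$ of the initial cube. Their boxes have sides at most $2^{-m-h_{k}}$, so these turns are affine on them. This defines $Q_{k+1}$ and
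\[
F_{k+1}=G_{k}'G_{k}F_{k},
\]
and (1)--(3) hold. Here $G_{k}$ consists of the layers applied in the heavy loops of the $k$-breaks, and $G_{k}'$ of everything else.

\begin{lem}\label{lem:light}
For every $p<\infty$, the cost of $G_{k}'$ decays exponentially in $k$.
\end{lem}

\begin{proof}
The moves, the shears and the change of profile use $O(k^{2})$ layers of size at most $C/\lambda_{k-1}$. By Lemma \ref{lem:typical}, the repairs are supported in disjoint cubes of total volume $O(\epsilon_{k})$. Their pieces are no smaller than the $(k+1)$-cells which they contain. Apply Lemma \ref{lem:repair} with $n=\lceil(K+1)n_{k+1}\rceil$, and bound $\tau$ by Lemma \ref{lem:depth}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The costs of the maps $G_{k}$ need not be summable, so we run different levels in parallel.

Let $\nu_{k}$ be the contribution to $\nu$ of the levels below $k$. Both $\nu_{k}$ and $\nu_{k+1}$ are constant on the boxes $Q_{k-1}$, which are preserved by $G_{k}$ and $G_{k}'$. We may thus view them as functions on $\Omega$, with $\nu_{0}=\nu_{1}=0$. Let $G_{k,j}$ be the restriction of $G_{k}$ to $\{\nu_{k}=j,\ \nu_{k+1}=j+1\}$, and let $G_{k,j}'$ be the restriction of $G_{k}'$ to $\{\nu_{k+1}=j\}$. Both are extended by the identity.

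Concatenate the fields in the following order. First comes $F_{0}$. Then, for $j=0,1,2,\dots$, come the maps $G_{k,j}'$ in increasing order of $k$, followed by all the maps $G_{k,j}$ simultaneously. Since $\nu_{k}$ increases with $k$, any two factors whose original order has been changed have disjoint supports. So the factors of levels below $k$ still compose to $F_{k}$.

For fixed $j$ the maps $G_{k,j}$ together form $CL$ layers of size at most $\mu(\nu>j)$. At level $k$ only the indices $j\leq k+1$ occur, and the bound of Lemma \ref{lem:light} holds for each $G'_{k,j}$. By Corollary \ref{cor:heavy} and Lemma \ref{lem:light} the total cost is finite for every $p$. We obtain $F\in\cG(\Omega)$ with $F_{k}\to F$ in measure.

The boxes $Q_{k}(x)$ decrease, and for $k\geq2$ their sides are at most $2^{-h_{k-2}}$. Let $\phi(x)$ be their limit point. By (2), $\phi$ takes $\mu$ to Lebesgue measure. By (1) and (3), both $F_{k}\phi(x)$ and $\phi(Tx)$ lie in $Q_{k-1}(Tx)$. Hence $F\circ\phi=\phi\circ T$.

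Finally $\phi(x)$ determines $Q_{0}(x)$, and therefore the atom of $\cP$ which contains $x$. Since $F$ is invertible and $\cP$ is a generator, $\phi$ is an isomorphism. \qed

\section*{Appendix: Proof of Theorem \ref{thm:turn}}

We first show that a Sobolev flow can slide along a flat wall, by collapsing the wall to a point. Write $z=(x,y)\in\RR^{d-1}\times\RR$.

\begin{lem}\label{lem:slip}
Let $v$ be a divergence free field on $\{y>0\}$ with bounded support, which lies in $L^{1}_{t}W^{1,p}$ of this half space for all $p<\infty$. Suppose that for small $y$ it has the form
\[
v=(v'(t,x),\,-y\operatorname{div}v'(t,x)).
\]
Then its time one map, extended by the identity to $\{y<0\}$, belongs to $\cG$.
\end{lem}

\begin{proof}
Suppose that this form holds for $y\leq2\delta$ and that $v$ vanishes for $|x|\geq R$. Take smooth compactly supported functions $0\leq f(x),\chi(y)\leq1$, equal to one for $|x|\leq R$ and for $|y|\leq2\delta$ respectively, with $x\cdot\nabla f\geq-1/2$. The field
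\[
b=\big(-(y\chi)'fx,\ y\chi\operatorname{div}(fx)\big)
\]
is divergence free. Let $V_{s}$ be the flow of $b(z)+z$. It multiplies $|y|$ by at least $e^{s/2}$ for $s\geq0$. In the region $|x|\leq R$, $|y|\leq2\delta$ it is given by $(x,y)\mapsto(x,e^{ds}y)$.

The maps $e^{-s}V_{s}$ form the flow of the field $e^{-s}b(e^{s}z)$, whose gradient has $L^{p}$ norm $e^{-sd/p}\|\nabla b\|_{p}$. They are eventually constant in $s$, locally uniformly off $\{y=0\}$. Hence their limit $\Theta$ belongs to $\cG$, is a volume preserving diffeomorphism of each open half space, and satisfies $\Theta V_{s}=e^{s}\Theta$.

Near $y=0$ the field $v$ is invariant under $V_{s}$. Therefore the support of $\Theta_{*}v$ meets $\{y=0\}$ only at the origin, and near the origin $\Theta_{*}v$ is homogeneous of degree one. Summing over dyadic shells, we see that its extension by zero is admissible. Its time one map, conjugated by $\Theta$, is the required map.
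\end{proof}

\begin{lem}\label{lem:bigturn}
The turns of $\Omega$ belong to $\cG$.
\end{lem}

\begin{proof}
Let first $d=2$. We claim that an area and orientation preserving diffeomorphism $g$ of a smoothly bounded closed disc $D$, extended by the identity, is in $\cG$.

The boundary map of $g$ is a finite product of time one maps of smooth time dependent fields $v'$ supported in short arcs. Straighten such an arc by a smooth element of $\cG$, and extend $v'$ to $D$ by the stream function $y\chi(y)v'(t,x)$, with $\chi$ a cutoff of small support. By Lemma \ref{lem:slip} the resulting maps of $D$ are in $\cG$. So we may assume that $g$ fixes $\partial D$ pointwise. The group of such maps is connected, by the theorems of Smale and Moser \cite{Sm,Mo}. Thus $g$ is generated by a smooth divergence free field vanishing on $\partial D$, whose extension by zero is Lipschitz. This proves the claim.

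Near a corner of the square use polar coordinates $(\rho,\vartheta)$, and take a Hamiltonian $\rho^{2}\psi(\vartheta)$, cut off at a small radius. Its field is Lipschitz, and near the corner it takes rays to rays. For a suitable $\psi$ its time one map opens the right angle to a straight one. Doing this symmetrically at the four corners, we get an element of $\cG$ which commutes with the quarter rotation and takes the square to a smoothly bounded disc. The claim now gives the lemma for $d=2$.

Suppose that $v'$ generates a turn in $\RR^{d-1}$, and let $\chi$ be a cutoff equal to one on $[0,2]$. Apply Lemma \ref{lem:slip} to the field $(\chi(y)v',0)$ on $\{y>0\}$ and on $\{y>1\}$. The quotient of the two maps is the turn in dimension $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:turn}]
It remains to confine the field to $\Omega$. By Lemma \ref{lem:bigturn}, the turn of a box is generated inside a concentric enlargement of the box by a fixed factor. Call the turn \emph{interior} if this enlargement lies in $\Omega$.

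Divide $\Omega$ into $n^{d}$ equal cubes. Two adjacent cubes are exchanged by six turns, as in Lemma \ref{lem:moves}(a). So there is an integer $M$ with the following property. If $I$ is the set of cubes at distance at least $M/n$ from $\partial\Omega$, then every permutation of $I$, together with any turns of its cubes, is a product of $Cn^{2d}$ interior turns. Let $I'\subset I$ consist of the cubes at distance at least $2M/n$ from $\partial\Omega$, and let $Z$ be the complement of $I'$.

For $S\subset\{1,\dots,d\}$ let $\sigma_{S}$ exchange, at both ends of each coordinate in $S$, the outer slab of width $M/n$ with the next one. It is a product of $C$ layers of size at most $C/n$. The sets $\sigma_{S}I$ contain $I'$ and together cover all the cubes.

For large $n$ there is therefore an involution $\tau$, exchanging $Z$ with a subset $Z'$ of $I'$, which is a product of $2^{d}$ conjugates of permutations of $I$ by the maps $\sigma_{S}$. Any permutation of the cubes takes at least $\#Z$ elements of $I'$ into $I'$. After multiplication on both sides by permutations of $I'$ it fixes $Z'$ pointwise, and it is then conjugate by $\tau$ to a permutation of $I'$.

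A turn of $\Omega$ is a permutation of the cubes followed by a turn of each. We conclude that it is a product of $Cn^{2d}$ interior turns and of $C$ layers of size at most $C/n$, whose boxes have ratios of sides at most $2$.

Apply the same decomposition in each box of these layers, and continue, using $n=2^{j}n^{(0)}$ at generation $j$, with $n^{(0)}$ large. The interior turns of generation $j$ have total cost at most $C_{p}^{j+1}2^{-j(j-1)/(2p)}$, which is summable. Those of the first $j$ generations compose to the required turn outside a set of measure at most $C^{j}2^{-j(j-1)/2}$. Their concatenation is thus an admissible field in $\Omega$ which generates the turn.
\end{proof}

\end{document}
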